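# The hyperfinite II₁ factor and true arithmetic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the ultrapowers of the hyperfinite II₁ factor $R$, and all separable factors elementarily equivalent to $R$. The complete invariant is a model of true arithmetic. In particular, $R^{\mathcal U}\cong R^{\mathcal V}$ if and only if the semirings $\mathbb N^{\mathcal U}$ and $\mathbb N^{\mathcal V}$ are isomorphic. We also determine all definable predicates on $R$. It follows that the theory of $R$ has Turing degree $0^{(\omega)}$ and no axiomatization of bounded quantifier complexity, and that tensor products do not preserve elementary equivalence. The same method shows that existentially closed II₁ factors have continuum many theories.

## 1. Introduction

### Previous results

Two basic problems in the model theory of von Neumann algebras are to decide when two ultrapowers of an algebra are isomorphic, and to describe the algebras elementarily equivalent ($\equiv$) to a given one.

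Under the continuum hypothesis, all nonprincipal ultrapowers over $\mathbb N$ of a separable II₁ factor are isomorphic (Ge–Hadwin [GeH]). If it fails, they are not (Farah–Hart–Sherman [FHS1]), and there are $2^{\mathfrak c}$ of them (Farah–Shelah [FS]). Dabrowski [Da] axiomatized Ocneanu ultraproducts and extended this dichotomy to types II$_\infty$ and III$_\lambda$, $\lambda\neq0$. These results count ultrapowers but give no isomorphism criterion.

Every II₁ factor has continuum many separable elementarily equivalent companions [FHS3]. To my knowledge they have not been classified for any II₁ factor. The theory of $R$ is known not to be model complete [FGHS], and its universal part is not computable (Goldbring–Hart [GH], using MIP*=RE).

Many theories of II₁ factors have been distinguished, notably by Boutonnet–Chifan–Ioana [BCI] and Peterson [Pe]. The closest work is that of Ando–Goldbring [AG] and Alekseev–Thom [AT2], who recently found continuum many theories of matrix ultraproducts. Alekseev and Thom also show that isomorphisms of matrix ultraproducts preserve internal subalgebras.

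### New results

A *model of true arithmetic* is a semiring $N\equiv(\mathbb N,+,\cdot)$. Carrying out the construction of $R$ inside $N$ gives a II₁ factor $R(N)\equiv R$, defined in Section 2. An elementary embedding $\sigma:N\to N'$ induces an elementary embedding $R(\sigma)$. We have $R(\mathbb N)=R$ and $R(\mathbb N^{\mathcal U})=R^{\mathcal U}$.

Throughout, ultrafilters are countably incomplete, on arbitrary index sets. This includes all nonprincipal ultrafilters on $\mathbb N$. All results are in ZFC.

**Theorem A.** $R^{\mathcal U}\cong R^{\mathcal V}$ if and only if $\mathbb N^{\mathcal U}\cong\mathbb N^{\mathcal V}$. More precisely, every isomorphism $R^{\mathcal U}\to R^{\mathcal V}$ is uniquely of the form $\gamma\circ R(\sigma)$, where $\sigma$ is a semiring isomorphism and $\gamma$ is an automorphism implemented by a unitary of $R^{\mathcal V}$ on each separable subalgebra.

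**Theorem B.**

1. Every separable II₁ factor $M\equiv R$ is isomorphic to $R(N)$ for a countable model $N$ of true arithmetic, unique up to isomorphism.
2. For any models $N,N'$, every elementary embedding $R(N)\to R(N')$ is approximately unitarily equivalent to $R(\sigma)$ for exactly one elementary embedding $\sigma:N\to N'$. In particular,
$$\operatorname{Aut}(R(N))=\overline{\operatorname{Inn}}(R(N))\rtimes\operatorname{Aut}(N).$$

Call a bounded, uniformly continuous function of contractions in $R$ *arithmetical* if its values on rational matrices are definable in $(\mathbb N,+,\cdot)$.

**Theorem C.** The definable predicates on $R$ are exactly the uniform limits of arithmetical functions invariant under simultaneous unitary conjugation.

**Corollary D.**

1. The theory of $R$ is many-one equivalent to true arithmetic.
2. For every $n$, some II₁ factor $M\not\equiv R$ agrees with $R$ on all sentences with at most $n$ quantifier blocks. In particular, the theory of $R$ is not $\forall\exists$-axiomatizable.
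3. A separable II₁ factor $M$ satisfies $M\bar\otimes M\equiv R$ only if $M\cong R$. Hence tensor products do not preserve elementary equivalence.
4. $R$ is the only separable model of its theory that is existentially closed among Connes-embeddable factors.
5. Let $M$ be $R\bar\otimes B(\ell^2)$ or a Powers factor $R_\lambda$ with $\lambda\in(0,1)$ rational. For ultrafilters on $\mathbb N$, the Ocneanu ultrapowers $M^{\mathcal U},M^{\mathcal V}$ are isomorphic if and only if $\mathbb N^{\mathcal U}\cong\mathbb N^{\mathcal V}$.

The case $n=2$ of (2) answers Problem 45 of [KE]. Part (3) answers a question of Jekel. Farah and Ghasemi [FG] had proved preservation when tensoring with type I algebras.

**Theorem E.** Existentially closed II₁ factors have continuum many different theories. Moreover, no II₁ factor has a computable theory.

### Method and credit

The main step is that a single formula defines all finite sets of matrices in $R$, and that every set it defines in $R$ is approximately finite.

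Definability of bicommutants through spectral gap is a known tool [Go]. Recognizing group elements by a comultiplication appears in [IPV], and is used for definability in [AG]. Lemma 4.3 uses the averaging argument of Gowers and Hatami [GoH]; closely related stability theorems are in [AT1, DT]. Section 7 follows the classical strategy for existentially closed groups and division rings [HW].

## 2. Conventions and the factors $R(N)$

Algebras are tracial, except in Corollary D(5), and embeddings are unital and trace-preserving. We write $M_1$ for the operator norm unit ball, and put $\|x\|_2=\max_j\|x_j\|_2$ for tuples. Given an ultrafilter, $(\eta_i)$ denotes a family of positive numbers tending to $0$ along it.

*Formulas* are built from $\operatorname{Re}\tau(P(x))$ and $\|P(x)\|_2$, for $*$-polynomials $P$ over $\mathbb Q(i)$, using rational affine combinations, max, min, and sup and inf over the unit ball. They are Lipschitz, and uniformly dense among all formulas of continuous logic. We identify $\operatorname{Th}(M)$ with the set of pairs $(\varphi,r)$, where $\varphi$ is a sentence, $r\in\mathbb Q$ and $\varphi^M<r$.

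A *definable predicate* on $R$ is a uniform limit of formulas. It has a canonical interpretation in every $M\equiv R$, which elementary embeddings preserve. We use Łoś's theorem, the Tarski–Vaught test, countable saturation of ultrapowers, and the Keisler–Shelah theorem that elementarily equivalent structures have isomorphic ultrapowers [BBHU].

The *orbit distance* between tuples is
$$d(x,y)=\inf_{u\in U(M)}\|x-uyu^*\|_2 .$$
Writing $u=\exp(i\pi\operatorname{Re}z)$ shows that $d$ is a uniform limit of formulas. Embeddings $\alpha,\alpha'$ are *approximately unitarily equivalent* if $d(\alpha(x),\alpha'(x))=0$ for all finite tuples $x$.

Realize $R=\bar\bigotimes_{m\ge1}M_m(\mathbb C)$, and let $A_m\cong M_{m!}(\mathbb C)$ be the product of the first $m$ factors. Fix a computable enumeration $(q_n)_{n\in\mathbb N}$ of the contractions in $\bigcup_m A_m$ with entries in $\mathbb Q(i)$. For a tuple $n$, let $q_n$ be the corresponding tuple.

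A bounded uniformly continuous $P:R_1^k\to\mathbb R$ is *arithmetical* if
$$\{(n,r)\in\mathbb N^k\times\mathbb Q: P(q_n)<r\}$$
is definable in $\mathbb N$. Since the $q_n$ are dense in $R_1$, all formulas are arithmetical. So is $d$, since rational unitaries are dense in $U(R)$.

For a tuple $a=(a_i)_{\mathcal U}$ in $\mathbb N^{\mathcal U}$, put $q_a=(q_{a_i})_{\mathcal U}$. Every tuple of contractions in $R^{\mathcal U}$ has this form. Put $P^{\mathcal U}(x)=\lim_{\mathcal U}P(x_i)$. For arithmetical $P$,
$$P^{\mathcal U}(q_a)=\inf\{r\in\mathbb Q:\ \mathbb N^{\mathcal U}\models\text{“}P(q_a)<r\text{”}\}.\tag{1}$$
Thus this value depends only on the arithmetic type of $a$.

Given $N\equiv\mathbb N$, choose an elementary inclusion $N\preceq\mathbb N^{\mathcal U}$ and define
$$R(N)=W^*(q_a:a\in N)\subset R^{\mathcal U}.$$
By (1), the moments of the generators depend only on $N$. So $R(N)$ is well defined, and an elementary embedding $\sigma:N\to N'$ induces an embedding $R(\sigma):q_a\mapsto q_{\sigma(a)}$.

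**Lemma 2.1.** The $q_a$, $a\in N$, are dense in $R(N)_1$. The inclusion $R(N)\subset R^{\mathcal U}$ and all the maps $R(\sigma)$ are elementary.

*Proof.* Let $\varphi$ be a formula and $a$ a tuple in $N$. If $\inf_y\varphi(q_a,y)<r$ in $R^{\mathcal U}$, then the arithmetic statement "$\exists b\ \varphi^R(q_a,q_b)<r$" holds in $\mathbb N^{\mathcal U}$, hence in $N$. Therefore
$$\inf_{y\in (R^{\mathcal U})_1}\varphi^{R^{\mathcal U}}(q_a,y)=\inf_{b\in N}\varphi^{R^{\mathcal U}}(q_a,q_b).$$
Taking $\varphi=\|P(x)-y\|_2$ for polynomials $P$ gives density. The Tarski–Vaught test then gives $R(N)\preceq R^{\mathcal U}$. By (1) and density, $R(\sigma)$ is elementary. ∎

## 3. One formula defines all finite sets

Let $\Gamma=SL_3(\mathbb Z)$, generated by its six elementary matrices. By property (T), there is an integer $\kappa\geq1$ with the following property. If $u=(u_1,\dots,u_6)$ is the image of the generators under a homomorphism $\Gamma\to U(M)$, and $g$ is any element of the image, then
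$$\|[g,z]\|_2\le\kappa\max_j\|[u_j,z]\|_2\qquad(z\in M).$$
Define
$$\beta(y;u)=\sup_z\Big(\|[y,z]\|_2-\kappa\max_j\|[u_j,z]\|_2\Big).$$
This formula is nonnegative and $2\kappa$-Lipschitz in $u$. For $g,u$ as above,
$$\beta(g;u)=0.\tag{2}$$

Recall that $M$ is *existentially closed* (e.c.) if infima of quantifier-free formulas with parameters in $M$ keep their value in every tracial extension of $M$. Such algebras are II₁ factors [FGHS].

**Lemma 3.1.** Let $B\subset M$ be a von Neumann subalgebra and $u\in B_1^6$. Suppose either that $M$ is a II₁ factor and $B$ is finite-dimensional, or that $M$ is e.c. Then
$$\|y-E_B(y)\|_2\le\beta(y;u)\qquad(y\in M_1).$$

*Proof.* In the first case $(B'\cap M)'\cap M=B$. So $E_B(y)$ lies in the closed convex hull of the elements $zyz^*$ with $z\in U(B'\cap M)$. Each of these is within $\beta(y;u)$ of $y$.

In the second case, compute $\beta$ in $M*_B(B\bar\otimes L\mathbb Z)$. The generator $z$ of $L\mathbb Z$ commutes with $u$, and $\|[y,z]\|_2=\sqrt2\,\|y-E_B(y)\|_2$ by freeness. ∎

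For a tuple of contractions $p=(u,v,w,e,f_1,\dots,f_{2k})$, define
$$\theta(y;p)=6\beta(y;u)+\|vyv^*-ywyw^*\|_2+2(1-\|y\|_2).$$
Put $b_l(y)=(y^*f_ly)\,e\,(y^*f_ly)^*$ and $t_l(y)=b_l(y)e^*+e^*b_l(y)$. Let $T(y;p)$ be the $k$-tuple with entries $\frac12(t_{2j-1}(y)+t_{2j}(y))$. It is $8$-Lipschitz in $y\in M_1$. Our formula is
$$F_k(x;p)=\inf_y\big(\|x-T(y;p)\|_2+8\theta(y;p)\big).$$
It is nonnegative and $1$-Lipschitz in $x$.

Call a II₁ factor $M$ *strongly closed* if every separable tracial extension of a separable subalgebra $Q\subset M$ embeds in $M$ over $Q$. Such a factor is e.c. One exists: form a chain of II₁ factors of length $\omega_1$, using amalgamated free products at each step to adjoin all separable extensions of all separable subalgebras.

**Proposition 3.2.** Let $\emptyset\neq S\subset M_1^k$, where $M$ is a II₁ factor. Suppose that either

(a) $S$ is finite and its entries lie in a matrix subfactor $Q\subset M$; or

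(b) $S$ is countable and $M$ is strongly closed.

Then $F_k(\cdot\,;p)=\operatorname{dist}(\cdot,S)$ for some $p$.

*Proof.* In case (a), let $G$ be a finite quotient of $\Gamma$ with $|G|\ge|S|$. In case (b), let $G=\Gamma$ and $Q=W^*(S)$. Enumerate $S=\{x^g:g\in G\}$, allowing repetitions. A contraction in a finite von Neumann algebra is an average of two unitaries, so write
$$x^g_j=\tfrac12(h^g_{2j-1}+h^g_{2j}),\qquad h^g_l\in U(Q).$$

*The parameters.* Let $\Lambda$ be the group of permutations of $G\times G$ generated by left translations and by
$$v(a,b)=(a,ab),\qquad w(a,b)=(b,a).$$
Identify $g\in G$ with translation by $(g,1)$. Then $wgw^{-1}=(1,g)$ and $vgv^{-1}=(g,g)$. Set $h^s_l=1$ for $s\in\Lambda\setminus G$.

Let $\Lambda$ act by the Bernoulli shift on $D=\bar\bigotimes_{s\in\Lambda}(Q\otimes M_2)$. Identify $Q$ with $Q\otimes1$ at the site $1$, and put $e=1\otimes e_{12}$ at that site. We want unitaries $f_l$ implementing the automorphisms
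$$\bigotimes_{s\in\Lambda}\operatorname{Ad}\operatorname{diag}(h^s_l,1).$$

In case (a), such unitaries already lie in the finite-dimensional algebra $C=D\rtimes\Lambda$. Since $C=Q\otimes(Q'\cap C)$ and $Q'\cap M$ is a II₁ factor, $C$ embeds in $M$ over $Q$. In case (b), take $C=D\rtimes(\Lambda*\mathbb F_{2k})$, with the free generators $f_l$ acting by these automorphisms. It embeds over $Q$ by strong closedness.

Regard $C$ as a subalgebra of $M$, and $\Lambda$ as a group of unitaries. Let $u$ be the images in $G$ of the generators of $\Gamma$. This specifies $p$.

*Values on $G$.* For $g\in G$, conjugation by $g^*f_lg$ acts at the site $1$ as $\operatorname{Ad}\operatorname{diag}(h^g_l,1)$. Hence $b_l(g)=h^g_l\otimes e_{12}$ and $t_l(g)=h^g_l$. Together with (2), this gives
$$T(g;p)=x^g,\qquad\theta(g;p)=0.$$
So $F_k(x;p)\le\operatorname{dist}(x,S)$.

*The reverse inequality.* Let $B=W^*(G)$. First take $y=\sum_g\hat y(g)g\in B_1$, and put $r=\|y\|_2$. Then
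$$\|vyv^*-ywyw^*\|_2^2=r^2+r^4-2\sum_g|\hat y(g)|^2\operatorname{Re}\hat y(g)=\sum_g|\hat y(g)|^2\|y-g\|_2^2 .$$
The last sum is at least $r^2\operatorname{dist}(y,G)^2$. As $\operatorname{dist}(y,G)\le2$, it follows that
$$\operatorname{dist}(y,G)\le\|vyv^*-ywyw^*\|_2+2(1-\|y\|_2).$$
The left side is $1$-Lipschitz on $M_1$, and the right side is $5$-Lipschitz. Applying the inequality to $E_B(y)$ and using Lemma 3.1 gives $\operatorname{dist}(y,G)\le\theta(y;p)$ for all $y\in M_1$.

Thus $\operatorname{dist}(T(y;p),S)\le8\theta(y;p)$, which gives $\operatorname{dist}(x,S)\le F_k(x;p)$. ∎

Hyperfiniteness gives a converse, valid for arbitrary parameters.

**Lemma 3.3.** For every $p$ in $R$ and $\delta>0$, the set $Z=\{x\in R_1^k:F_k(x;p)<\delta\}$ has a finite $5\delta$-dense subset.

*Proof.* Choose $m$ such that $E=E_{A_m}$ satisfies $16\kappa\|u-E(u)\|_2\le\delta$. By Lemma 3.1,
$$\|y-E(y)\|_2\le\beta(y;E(u))\le\beta(y;u)+\delta/8 .$$
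If $y$ witnesses $F_k(x;p)<\delta$, then $\|x-T(E(y);p)\|_2<2\delta$. So $Z$ lies in the $2\delta$-neighbourhood of the compact set $T((A_m)_1;p)$. A maximal $5\delta$-separated subset of $Z$ is therefore finite. ∎

We will represent integers by unitary orbits. Let $G_n=SL_3(\mathbb Z/2^{n+1})$, in its regular representation in the $|G_n|$-th tensor factor of $R$. Let $c_n$ be its six generators. Then $(c_n)$ is a computable family of rational tuples. Put $\delta_0=1/(4\kappa)$.

**Lemma 3.4.** If $m\ne n$, then $d(c_m,c_n)\ge\delta_0$.

*Proof.* Suppose that $m<n$ and that a conjugate $c'$ of $c_m$ satisfies $\|c'-c_n\|_2<\delta_0$. Put $B=W^*(c')$. For $g\in G_n$, (2) gives $\beta(g;c')\le1/2$, so $\|E_B(g)\|_2^2\ge3/4$ by Lemma 3.1. The elements of $G_n$ are orthonormal. Hence
$$\tfrac34|G_n|\le\dim B=|G_m|\le\tfrac12|G_n|,$$
a contradiction. ∎

For $a\in N$ we obtain a tuple $c_a=(c_{a_i})_{\mathcal U}$ in $R(N)$. These tuples satisfy the same separation estimate, and $R(\sigma)(c_a)=c_{\sigma(a)}$.

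## 4. Isomorphisms of ultrapowers

Fix an isomorphism $\alpha:R^{\mathcal U}\to R^{\mathcal V}$. It preserves the trace, and hence all formulas.

### Pseudofinite sets

Call $S\subset(R^{\mathcal U})_1^k$ *pseudofinite* if
$$S=\prod\nolimits_{\mathcal U}S_i=\{(x_i)_{\mathcal U}:x_i\in S_i\}$$
for nonempty finite sets $S_i\subset R_1^k$. Choosing nearest points shows that $\operatorname{dist}(x,S)=\lim_{\mathcal U}\operatorname{dist}(x_i,S_i)$ and that $S$ is closed.

**Proposition 4.1.** If $S$ is pseudofinite, so is $\alpha(S)$.

*Proof.* Perturb each $S_i$ by at most $\eta_i$ so that it lies in a matrix subfactor. Proposition 3.2 and Łoś's theorem give a parameter defining the distance to $S$. Its image $p=(p_i)_{\mathcal V}$ under $\alpha$ satisfies $F_k(\cdot\,;p)=\operatorname{dist}(\cdot,\alpha(S))$. In particular, the formula
$$\pi_k(p)=\sup_x\inf_{x'}\max\big(F_k(x';p),\ \|x-x'\|_2-F_k(x;p)\big)$$
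vanishes at $p$.

Put $\delta_i=\pi_k(p_i)+\eta_i$, so that $\delta_i\to0$ along $\mathcal V$. Let $Z_i=\{x:F_k(x;p_i)<\delta_i\}$. The definition of $\pi_k$ and the Lipschitz bound show that $Z_i\ne\emptyset$ and
$$|F_k(x;p_i)-\operatorname{dist}(x,Z_i)|\le\delta_i\qquad(x\in R_1^k).$$
By Lemma 3.3, $Z_i$ has a finite $5\delta_i$-dense subset $Y_i$. The closed sets $\alpha(S)$ and $\prod_{\mathcal V}Y_i$ have the same distance function, so they coincide. ∎

### Recovering arithmetic

**Proposition 4.2.** There is a semiring isomorphism $\sigma:\mathbb N^{\mathcal U}\to\mathbb N^{\mathcal V}$ such that $\gamma=\alpha\circ R(\sigma)^{-1}$ has the following property. For each $b\in\mathbb N^{\mathcal V}$ there are maps $h_i:\mathbb N\to R_1$ with
$$\gamma(q_n)=(h_i(n_i))_{\mathcal V}\qquad\text{for all }n=(n_i)_{\mathcal V}<b.\tag{3}$$

*Proof.* Call a pseudofinite set *discrete* if distinct points are at distance at least $1$.

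If $S=\prod_{\mathcal U}S_i$ is discrete, we may replace each $S_i$ by a maximal $\frac12$-separated subset. Indeed, each point of $S$ is then within $\frac12$ of a point of the new ultraproduct, so equals it. We use only such presentations of discrete sets. With them, $S$ is also the set-theoretic ultraproduct of the $S_i$.

A map $f:S\to(R^{\mathcal U})_1^l$ has pseudofinite graph if and only if it is induced by maps $f_i:S_i\to R_1^l$. For the nontrivial direction, write the graph as $\prod_{\mathcal U}H_i$. Let $f_i(s)$ be the second component of a point of $H_i$ whose first component is nearest to $s$. If $f$ takes values in a discrete set $\prod_{\mathcal U}S_i'$, we can arrange $f_i(S_i)\subset S'_i$ by moving to nearest points.

Put $\#S=(|S_i|)_{\mathcal U}$. By the preceding paragraph and the classical Łoś theorem, $\#S=\#S'$ exactly when there is a bijection $S\to S'$ with pseudofinite graph. In particular, $\#S$ does not depend on the presentation. Also, $\#$ is multiplicative on products, and additive on partitions of a discrete set into two discrete sets.

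Fix a Haar unitary $s\in R$. For $0<a\in\mathbb N^{\mathcal U}$, the set $I_a=\{s^n:n<a\}$ is discrete, with $\#I_a=a$. Here $s^n=(s^{n_i})_{\mathcal U}$. Proposition 4.1, applied to $\alpha$ and $\alpha^{-1}$, now shows that
$$\sigma(\#S)=\#\alpha(S),\qquad\sigma(0)=0$$
defines a semiring isomorphism.

Let $b=\sigma(a)>0$, and write $\alpha(I_a)=\prod_{\mathcal V}Y_i$. The order relation $\{(s^m,s^n):m\le n<a\}$ is pseudofinite. Its image is therefore an ultraproduct of relations on the $Y_i$, and these are linear orders for almost all $i$.

Enumerating each $Y_i$ increasingly gives a bijection $t:[0,b)\to\alpha(I_a)$ induced by coordinate maps. The initial segment ending at $t(j)$ has size $j+1$. The one ending at $\alpha(s^n)$ is $\alpha(I_{n+1})$, of size $\sigma(n)+1$. Hence $\alpha(s^n)=t(\sigma(n))$.

The map $s^n\mapsto q_n$ on $I_a$ has pseudofinite graph. So does the map $f:\alpha(s^n)\mapsto\alpha(q_n)$, which is consequently induced by coordinate maps. For $j<b$ we have $\gamma(q_j)=f(t(j))$. This proves (3). ∎

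### Coordinatewise homomorphisms are inner

**Lemma 4.3.** Let $A=\prod_{\mathcal V}A_{m_i}$ with $m_i\ge3$, and let $\gamma:A\to R^{\mathcal V}$ be an embedding. Suppose there are Borel maps $\phi_i:U(A_{m_i})\to R_1$ with finite range such that
$$\gamma((g_i)_{\mathcal V})=(\phi_i(g_i))_{\mathcal V}$$
for all families of unitaries $g_i\in A_{m_i}$. Then $\gamma$ is implemented by a unitary of $R^{\mathcal V}$.

*Proof.* Since the hypothesis holds for all families $(g_i)$, the values of $\phi_i$ are uniformly close to unitaries. After a perturbation, they are unitaries in some $A_{m'_i}\supset A_{m_i}$.

Suppress $i$, and write this inclusion as $M_\ell\otimes1_r\subset M_n$, with $n=\ell r$. Put $K=U(\ell)$. Along $\mathcal V$, uniformly in $g,h\in K$,
$$\|\phi(hg)-\phi(h)\phi(g)\|_2=o(1),\qquad\tau(\phi(g))=\tau(g)+o(1).$$

*Step 1: a nearby representation.* Let $\rho$ be right translation on $H=L^2(K;\mathbb C^n)$. Define an isometry $W:\mathbb C^n\to H$ by $(W\xi)(h)=\phi(h)\xi$. In the unnormalized Hilbert–Schmidt norm,
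$$\|\rho(g)W-W\phi(g)\|_{HS}=o(\sqrt n).\tag{4}$$
Thus $X=\int_K\rho(g)WW^*\rho(g)^*\,dg$ satisfies $\|X-WW^*\|_{HS}=o(\sqrt n)$.

The projection $P=1_{[1/2,1]}(X)$ has finite rank and commutes with $\rho$. It is a nearest projection to $X$, because $\|X-E\|_{HS}^2=\|X\|_{HS}^2+\operatorname{Tr}(E(1-2X))$ for finite rank projections $E$. Hence $\|P-WW^*\|_{HS}=o(\sqrt n)$.

It follows that $\operatorname{Tr}P=n+o(n)$ and $\operatorname{Tr}|P-WW^*|=o(n)$. By (4), the normalized character of $\rho|_{PH}$ is $\tau(g)+o(1)$, uniformly in $g$.

*Step 2: almost all weights are standard.* Let $\mu\in\mathbb Z^\ell$ be a random weight of $\rho|_{PH}$, counted with multiplicity. For $J\subset\{1,\dots,\ell\}$ put $\mu(J)=\sum_{j\in J}\mu_j$. Evaluate the character on the diagonal matrix equal to $z\in\mathbb T$ on $J$ and to $1$ elsewhere:
$$\mathbb E\,z^{\mu(J)}=\frac{|J|}{\ell}z+1-\frac{|J|}{\ell}+o(1).$$
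Taking Fourier coefficients gives $\mathbb P(\mu(J)\notin\{0,1\})=o(1)$, uniformly in $J$, and $\mathbb P(\sum_j\mu_j\ne1)=o(1)$.

An integer vector with sum $1$ that is not one of the basis vectors $\omega_1,\dots,\omega_\ell$ has a positive entry and a negative entry. These differ by at least $2$, so $\mu(J)\notin\{0,1\}$ for at least a quarter of all $J$. Averaging over $J$ shows that $\mu$ is a basis vector with probability $1-o(1)$.

*Step 3: almost all summands are standard.* Consider an irreducible representation of $K$ other than the standard one, with weight multiplicities $\nu(\cdot)$. Its highest weight is not $\omega_1$. So the simple raising operators are jointly injective on its $\omega_1$-weight space. By permutation invariance of multiplicities,
$$\nu(\omega_1)\le\nu(2\omega_1-\omega_2)+(\ell-2)\,\nu(\omega_1+\omega_2-\omega_3).$$
The permutation orbits of these three weights have sizes $\ell$, $\ell(\ell-1)$ and $\ell(\ell-1)(\ell-2)/2$. Since $\ell\ge3$, at most half of the weights of this representation are basis vectors.

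By Step 2, the nonstandard summands of $PH$ therefore have total dimension $o(n)$. After removing $o(n)$ dimensions from $P$, we may assume that $PH$ is a sum of at most $r$ standard representations.

Choose a partial isometry $L:H\to\mathbb C^n$ with initial projection $P$ and $L\rho(g)=(g\otimes1)L$. The contraction $x=LW\in M_n$ satisfies $\|x\|_2=1-o(1)$. By (4), $\|(g\otimes1)x-x\phi(g)\|_2=o(1)$. So $w=(x_i)_{\mathcal V}$ is a unitary, and $\gamma(g)=w^*gw$ for all $g\in U(A)$. ∎

**Proof of Theorem A.** A semiring isomorphism $\sigma$ gives the isomorphism $R(\sigma)$. Conversely, given $\alpha$, take $\sigma$ and $\gamma$ from Proposition 4.2.

A separable subalgebra of $R^{\mathcal V}$ lies in some $\prod_{\mathcal V}A_{m_i}$. To see this, choose $m_i\geq3$ so that $A_{m_i}$ approximates lifts of the first $\lfloor1/\eta_i\rfloor$ generators within $\eta_i$.

Choose $b_i$ such that every $g\in U(A_{m_i})$ is within $\eta_i$ of some $q_n$ with $n<b_i$. Let $n_i(g)$ be the least such $n$. With $h_i$ as in (3), the maps $\phi_i(g)=h_i(n_i(g))$ satisfy the hypothesis of Lemma 4.3. So $\gamma$ is implemented by a unitary on the given subalgebra.

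If $\sigma'$ also works, then $d(c_{\sigma(a)},c_{\sigma'(a)})=0$ for all $a$. Lemma 3.4 gives $\sigma=\sigma'$. ∎

## 5. Definable predicates and the classification of models

**Proof of Theorem C.** Formulas are arithmetical and unitarily invariant. Conversely, let $P$ be arithmetical and unitarily invariant. In any ultrapower, the induced function is preserved by each $R(\sigma)$, by (1). By Theorem A, it is then preserved by all automorphisms.

Fix $\mathcal U$ on $\mathbb N$. Suppose that tuples $x,y$ in $R^{\mathcal U}$ give the same value to all formulas. By Keisler–Shelah, some automorphism of an ultrapower of $R^{\mathcal U}$ sends $x$ to $y$. An iterated ultrapower is again an ultrapower of $R$. Hence $P^{\mathcal U}(x)=P^{\mathcal U}(y)$.

Let $\operatorname{tp}(x)$ be the sequence of values of all formulas at $x$. The closure of
$$\{(\operatorname{tp}(x),P(x)):x\in R_1^k\}$$
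in the product topology is compact and metrizable. Each of its points is $(\operatorname{tp}(x),P^{\mathcal U}(x))$ for some $x$ in $R^{\mathcal U}$. It is therefore the graph of a function of $\operatorname{tp}(x)$, which is continuous by compactness. The lattice version of the Stone–Weierstrass theorem shows that $P$ is a uniform limit of formulas. ∎

A *definable family* is a family of tuples $z_n=q_{g(n)}$, where $g:\mathbb N^r\to\mathbb N^k$ is definable. For such a family, and for nonempty definable $X\subset\mathbb N^r$, put
$$P_X(x^1,\dots,x^r)=\inf_{n\in X}\max_j d(x^j,c_{n_j}),$$
$$P_z(x^1,\dots,x^r,y)=\inf_{n\in\mathbb N^r}\max\Big(\max_j d(x^j,c_{n_j}),\ d(y,z_n)\Big).$$
Here each $x^j$ is a $6$-tuple. By Theorem C, these are definable predicates.

In $R(N)$ they are given by the same expressions, with $n$ ranging over $X^N$ or $N^r$. For arguments of the form $q_b$, this follows from (1) and $N\preceq\mathbb N^{\mathcal U}$, as in Lemma 2.1. The general case follows by density.

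**Proof of Theorem B(2).** Let $\alpha:R(N)\to R(N')$ be elementary. For $a\in N$ we have $P_{\mathbb N}(\alpha(c_a))=0$. By Lemma 3.4 there is a unique $\sigma(a)\in N'$ with $d(\alpha(c_a),c_{\sigma(a)})=0$.

Since $a\in X^N$ if and only if $P_X(c_{a_1},\dots,c_{a_r})=0$, the map $\sigma$ is elementary.

Now take $z_n=q_n$. The predicate $P_z$ vanishes at $(c_{a_1},\dots,c_{a_r},q_a)$, hence at $(c_{\sigma(a_1)},\dots,c_{\sigma(a_r)},\alpha(q_a))$. By Lemma 3.4 this forces $d(\alpha(q_a),q_{\sigma(a)})=0$. By density, $\alpha$ is approximately unitarily equivalent to $R(\sigma)$.

Uniqueness follows from Lemma 3.4. The assignment $\alpha\mapsto\sigma$ respects composition and has the section $\sigma\mapsto R(\sigma)$. This gives the statement about automorphisms. ∎

**Proof of Theorem B(1).** Uniqueness of $N$ follows from (2). For existence, assume $M\preceq R^{\mathcal U}$. Call a tuple $y$ of contractions in $R^{\mathcal U}$ *$M$-approximable* if $\inf_x d(x,y)=0$, where $x$ ranges over tuples in $M_1$. Set
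$$N=\{a\in\mathbb N^{\mathcal U}:c_a\text{ is }M\text{-approximable}\}.$$
This set is countable, by separability and Lemma 3.4. We prove three claims.

*(i) If $x\in M_1^6$ and $d(x,c_a)<\delta_0/2$, then $a\in N$.*

Choose $t$ with $d(x,c_a)<t<\delta_0/2$. The predicate $\max(P_{\mathbb N}(y),d(x,y)-t)$ vanishes at $y=c_a$. By elementarity, for every $\varepsilon>0$ it is less than $\varepsilon$ at some $y$ in $M$. Then $d(y,c_b)<\varepsilon$ for some $b$, and $d(c_a,c_b)<2t+2\varepsilon$. For small $\varepsilon$ this forces $b=a$.

*(ii) For $y\in M_1^r$ and $0<\varepsilon<\delta_0/2$, there is $a\in N^r$ with $d(y,q_a)<\varepsilon$.*

Take $z_n=q_n$. Since $y=q_b$ for some tuple $b$ in $\mathbb N^{\mathcal U}$, we have $\inf_xP_z(x,y)=0$ in $R^{\mathcal U}$, hence in $M$. So there are $x^j$ in $M$ and a tuple $a$ with $d(x^j,c_{a_j})<\varepsilon$ and $d(y,q_a)<\varepsilon$. By (i), $a\in N^r$.

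*(iii) If $z$ is a definable family and $a\in N^r$, then $z_a$ is $M$-approximable.*

Let $0<\varepsilon<\delta_0/2$, and choose $x^j$ in $M$ with $d(x^j,c_{a_j})<\varepsilon$. Then $P_z(x,z_a)<\varepsilon$. By elementarity, $P_z(x,y)<\varepsilon$ for some $y$ in $M$. By Lemma 3.4, the index witnessing this is $a$. Thus $d(y,z_a)<\varepsilon$.

By (ii), $N$ is nonempty. Applying (iii) to $z_n=c_{g(n)}$ shows that $N$ is closed under all definable functions $g$. Least witnesses are definable in arithmetic, so $N\preceq\mathbb N^{\mathcal U}$.

Put $M'=R(N)\preceq R^{\mathcal U}$. By (ii), tuples in $M_1$ are $M'$-approximable. By (iii) and density, tuples in $M'_1$ are $M$-approximable. We finish with an approximate intertwining.

Suppose $x\in M_1^n$ and $x'\in(M'_1)^n$ satisfy $d(x,x')<2^{-n}$, and let $y\in M_1$. Choose $(x'',y')$ in $M'_1$ with
$$d((x,y),(x'',y'))<\min\big(2^{-n-1},\,2^{-n}-d(x,x')\big).$$
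Then $d(x',x'')<2^{-n}$. By elementarity this distance can be computed in $M'$. After conjugating $(x'',y')$ by a unitary of $M'$, we have $\|x'-x''\|_2<2^{-n}$. The same step works with $M$ and $M'$ exchanged.

Alternate the two steps, adding terms of dense sequences in $M_1$ and $M'_1$, each term infinitely often. Every coordinate converges. The limits are dense sequences in the two unit balls whose corresponding initial segments have orbit distance $0$. They have the same moments, so $M\cong M'$. ∎

## 6. Proof of Corollary D

**(1)** Replacing quantifiers over $R_1$ by quantifiers over the $q_n$ effectively translates $\varphi^R<r$ into a sentence of arithmetic.

For the converse, approximate and truncate the predicates of Section 5 to obtain four fixed $[0,1]$-valued formulas:

- a formula $D$, equal to $1$ where $P_{\mathbb N}=0$ and to $0$ where $P_{\mathbb N}\ge\delta_0/4$;
- for $X$ the relation of equality, addition or multiplication, a formula $\chi_X$, equal to $1$ where $P_X\le\delta_0/4$ and to $0$ where $P_X\ge3\delta_0/4$.

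If $D(x)>0$, then $d(x,c_n)<\delta_0/4$ for a unique $n$. On such tuples the $\chi_X$ give the exact truth values of the three relations.

Translate negation by $1-(\cdot)$, conjunction by min, and an existential quantifier by $\sup_x\min(D(x),\cdot)$. By induction, each sentence of arithmetic becomes a sentence whose value in $R$ is its truth value.

**(2)** Let $T_n$ consist of the axioms for II₁ factors and all rational bounds, true in $R$, on prenex sentences with at most $n$ quantifier blocks. The first translation in (1) has bounded complexity on these sentences, so $T_n$ is arithmetical.

By the completeness theorem for continuous logic [BP], the strict rational upper bounds implied by a theory are computably enumerable relative to its axioms. If all models of $T_n$ were elementarily equivalent to $R$, then $\operatorname{Th}(R)$ would be arithmetical. This contradicts (1) and Tarski's undefinability theorem.

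**(3)** Suppose $M\bar\otimes M\equiv R$. By Theorem B, $M\bar\otimes M\cong R(N)$ for some $N$. The flip induces an automorphism of $N$ whose square is the identity. It preserves a linear order, so it is trivial. Thus the flip is approximately inner. By Connes [Co, Theorem 5.1], this characterizes $M\cong R$.

For countable nonstandard $N$, we therefore have $R(N)\equiv R$ but $R(N)\bar\otimes R(N)\not\equiv R\bar\otimes R$.

**(4)** It is known that $R$ is e.c. among embeddable factors [FGHS]. By Theorem B, any other separable model is $M=R(N)\preceq R^{\mathcal U}$ with $N$ nonstandard.

Computably enumerate the elements of $G_n$ as $g_{n,j}$, $j<|G_n|$. Also enumerate all pairs $(\varphi_l,r_l)$ of an existential formula in seven variables and a rational. The relation $\varphi_l^R(c_n,g_{n,j})<r_l$ is computably enumerable in $(l,n,j)$, hence definable.

Since $|G_n|>2^n$, for every $n$ there are $j\ne j'$ for which this relation agrees at all $l<n$. Apply this statement in $N$ to a nonstandard $n$. We obtain $g,g'\in M$ such that $(c_n,g)$ and $(c_n,g')$ give the same value to all existential formulas, and
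$$\|g-g'\|_2=\sqrt2,\qquad\beta^M(g;c_n)=0.$$

By countable saturation, there is an embedding $\iota:M\to R^{\mathcal U}$ with $\iota(c_n)=c_n$ and $\iota(g)=g'$. Embed $M$ in $M_2(R^{\mathcal U})\cong R^{\mathcal U}$ by $x\mapsto\operatorname{diag}(x,\iota(x))$.

The unitary $e_{12}+e_{21}$ commutes with the image of $c_n$. Its commutator with the image of $g$ has $2$-norm $\sqrt2$. So the universal formula $\beta(g;c_n)$ changes value, and $M$ is not e.c. among embeddable factors.

**(5)** We have $(R\bar\otimes B(\ell^2))^{\mathcal U}\cong R^{\mathcal U}\bar\otimes B(\ell^2)$, and every amplification of $R^{\mathcal U}$ is isomorphic to $R^{\mathcal U}$. So the semifinite case follows from Theorem A.

The Powers state is periodic with centralizer $R$. As shown in [Da, §5], an isomorphism $R_\lambda^{\mathcal U}\cong R_\lambda^{\mathcal V}$ therefore gives $R^{\mathcal U}\bar\otimes B(\ell^2)\cong R^{\mathcal V}\bar\otimes B(\ell^2)$. This proves necessity.

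For sufficiency, take a diagonal projection $e\in A_m$ of trace $\lambda$. Intertwining the chains $(A_k)$ and $(eA_ke)$ by permutation matrices gives an isomorphism $\Theta:R\to eRe$ that acts computably on the $q_n$. The crossed product by this endomorphism is an injective III$_\lambda$ factor, hence is $R_\lambda$ [Co]. It is generated by $R$ and an isometry $s$ implementing $\Theta$, and has a periodic state with centralizer $R$.

The ultrapower state is periodic with centralizer $R^{\mathcal U}$ [AH, §4]. Its spectral subspaces are the spaces $R^{\mathcal U}s^k$, $k\geq0$, and their adjoints. Their multiplication and the state are determined by $(R^{\mathcal U},\Theta^{\mathcal U})$. Since $\Theta$ is computable, $R(\sigma)$ intertwines $\Theta^{\mathcal U}$ and $\Theta^{\mathcal V}$. It therefore extends, through the GNS representations, to an isomorphism $R_\lambda^{\mathcal U}\to R_\lambda^{\mathcal V}$. ∎

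## 7. Proof of Theorem E

### Interpreting discrete structures

Let $M$ be any II₁ factor. For a formula $\psi$ and rationals $a<b$, write
$$[\psi]_a^b=\max\Big(0,\min\Big(1,\frac{b-\psi}{b-a}\Big)\Big).$$
This equals $1$ when $\psi\le a$ and $0$ when $\psi\ge b$. With $\pi_1$ from Proposition 4.1, define
$$\pi'(p)=\sup_{x,x'}\big(\min(\|x-x'\|_2,\,1-\|x-x'\|_2)-F_1(x;p)-F_1(x';p)\big),$$
$$\operatorname{Adm}(p)=[\max(\pi_1(p),\pi'(p))]_0^{1/200},\qquad\operatorname{Dom}(x;p)=[F_1(x;p)]_{1/200}^{1/100}.$$

Suppose $\operatorname{Adm}(p)>0$, and let $Z_p=\{x:\operatorname{Dom}(x;p)>0\}$. The bound on $\pi'$ shows that distances in $Z_p$ are less than $1/10$ or greater than $9/10$. So being at distance less than $1/10$ is an equivalence relation. Let $\Omega_p$ be the set of classes. The bound on $\pi_1$ shows that $\Omega_p\neq\emptyset$ and that each class contains a point with $\operatorname{Dom}=1$.

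If $F_1(\cdot\,;p)$ is the distance to a nonempty $1$-separated set $S$, then $\operatorname{Adm}(p)=1$ and $\Omega_p$ is naturally identified with $S$.

To encode $k$-ary relations, put
$$\operatorname{Rel}_k(x;p')=[F_k(x;p')]_{3/10}^{7/10},$$
$$\operatorname{Adm}_k(p,p')=\Big[\sup_x\min\big(\min_j\operatorname{Dom}(x_j;p),\ F_k(x;p'),\ 1-F_k(x;p')\big)\Big]_{1/10}^{1/5}.$$
Suppose also that $\operatorname{Adm}_k(p,p')>0$. On tuples of points with $\operatorname{Dom}=1$, the value of $F_k$ is then below $1/5$ or above $4/5$. By the Lipschitz bound, $\operatorname{Rel}_k$ is $\{0,1\}$-valued on $Z_p^k$ and descends to a relation on $\Omega_p$.

Conversely, given a relation on $\Omega_p$, let $S\subset Z_p^k$ be a set of representatives of its tuples. If $F_k(\cdot\,;p')=\operatorname{dist}(\cdot,S)$, then $p'$ encodes this relation and $\operatorname{Adm}_k(p,p')=1$. The empty relation is encoded, also with $\operatorname{Adm}_k=1$, by taking $v=1$ and $w=0$ in $p'$, since then $F_k\ge8$.

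Now translate a sentence $\psi$ of pure second-order logic into a formula $\psi^*(p)$:

- Translate relation variables by $\operatorname{Rel}_k$, and equality by $[\|x-x'\|_2]_{1/10}^{9/10}$.
- Translate negation and conjunction by $1-(\cdot)$ and min.
- Translate an existential quantifier over points by $\sup_x\min(\operatorname{Dom}(x;p),\cdot)$.
- Translate one over $k$-ary relations by $\sup_{p'}\min(\operatorname{Adm}_k(p,p'),\cdot)$.

Finally, put $\psi^\#=\sup_p\min(\operatorname{Adm}(p),\psi^*(p))$.

### Undecidability

Let $\psi$ be obtained from a first-order relational sentence $\psi_0$ by existentially quantifying its relation symbols. If $\psi_0$ has no model, then $\psi^\#=0$ in $M$. If $\psi_0$ has a finite model, place that model on a finite set of orthonormal unitaries in a matrix subfactor. Proposition 3.2(a) then gives $\psi^\#=1$.

By Trakhtenbrot's theorem, no computable set separates the finitely satisfiable sentences from the unsatisfiable ones. So no algorithm approximates the values of sentences in $M$ within $1/3$.

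### Continuum many e.c. theories

Let $M$ be strongly closed, and suppose $\operatorname{Adm}(p)>0$. By Lemma 3.1, $Z_p$ lies within $1/100$ of the separable set $T(W^*(u)_1;p)$. Hence $\Omega_p$ is countable. By Proposition 3.2(b), every relation on $\Omega_p$ has a code with $\operatorname{Adm}_k=1$. The same proposition gives some $p$ with $\operatorname{Adm}(p)=1$ and $\Omega_p$ infinite.

By induction, $\psi^*(p)$ is the truth value of $\psi$ on $\Omega_p$ in full second-order logic. Given a sentence $\chi$ of second-order arithmetic, let $\psi$ say that there are relations satisfying the second-order Peano axioms and $\chi$. Then $\psi^\#$ is the truth value of $\chi$. So $\operatorname{Th}(M)$ computes true second-order arithmetic, and is not hyperarithmetical.

Next, we show that the set $\mathcal T$ of theories of separable e.c. factors is lightface $\Sigma^1_1$. Code a separable algebra by the moments of a dense sequence in its unit ball. The set of codes is arithmetical, and the theory is uniformly hyperarithmetical in the code.

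An algebra $Q$ is e.c. if and only if the following holds.

> Whenever $\varphi$ is existential, $r\in\mathbb Q$ and $\varphi^Q(a)>r$, there is a quantifier-free $\chi$ with $\chi(a)<0$ such that $\inf_x\max(\chi(x),\varphi(x)-r)\ge0$ in all tracial algebras.

The condition is sufficient, because it gives $\varphi(a)\ge r$ in every extension. If it fails, compactness gives an algebra $Q'$ containing a tuple $a'$ with the same moments as $a$ and with $\varphi^{Q'}(a')\le r$. Amalgamating $Q$ and $Q'$ over $W^*(a)$ shows that $Q$ is not e.c.

It suffices to test tuples $a$ from the dense sequence. By the completeness theorem [BP], validity in all tracial algebras is arithmetical. So being e.c. is an arithmetical property of codes, and $\mathcal T$ is $\Sigma^1_1$.

The same criterion shows that a separable elementary submodel of $M$ is e.c. Thus $\mathcal T$ contains $\operatorname{Th}(M)$. By Harrison's effective perfect set theorem [Mo, 4F.1], a $\Sigma^1_1$ set with a non-hyperarithmetical member contains a nonempty perfect set. Therefore $|\mathcal T|=2^{\aleph_0}$. ∎
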